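\documentclass[a4paper,12pt]{article}
\usepackage[authoryear,round]{natbib}
\usepackage{amssymb,amsmath,amsthm,times,mathrsfs,fullpage}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\ve{\varepsilon}
\def\Gnp{\mathscr{G}_{n,p}}
\def\A{\mathscr{A}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Beating the greedy algorithm is as hard as beating\\
exhaustive search in random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $\Gnp$-model with $p$ fixed and $\kappa=1/(1-p)$, the greedy
algorithm finds an independent set of half the maximum size, and
exhaustive search finds a maximum one in time
$n^{(1/2+o(1))\log_\kappa n}$. Karp asked in 1976 whether the greedy
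size can be improved by a constant factor in polynomial time. We prove
that any such improvement lowers the constant $1/2$ of exhaustive
search. More precisely, this constant is optimal if and only if, for one
or equivalently every $\eta\in(0,1)$, the optimal time for finding an
independent set of size $(1+\eta)\log_\kappa n$ is
$n^{(\eta^2/2+o(1))\log_\kappa n}$. The analogous equivalence holds in
sparse random graphs. We also show that the planted clique conjecture
forbids coming within an additive constant of the maximum in polynomial
time, and that its $n^{\Omega(\log n)}$ version forbids coming within
some constant factor. The proofs turn an arbitrary algorithm that finds
one independent set into an algorithm that lists all of them, at nearly
the same cost per set.
\end{abstract}

\section{Introduction}

A set of vertices of a graph $G$ is \emph{independent} if it spans no
edge, and the \emph{maximum independent set (MIS) problem} asks for such
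a set of the largest possible size $\alpha(G)$. We consider this problem
in the $\Gnp$-model, where the pairs of $n$ vertices are joined
independently with probability $p$. For fixed $p$ and $\kappa:=1/(1-p)$,
one has $\alpha(G)\sim2\log_\kappa n$ with high probability, while the
greedy algorithm stops at about $\log_\kappa n$ vertices; see
\citet{gm75} and \citet{be76}. Two questions about the algorithmic side
of this model have been open since the 1970s.

The first is whether one can do substantially better than exhaustive
search. \citet{chvatal77} and \citet{pittel82} showed that a class of
branching algorithms has cost $n^{\Theta(\log n)}$, Pittel placing the
exponent between $\frac14\log_\kappa n$ and $\frac12\log_\kappa n$.
\citet{bhrz14} obtained precise asymptotics for the expected cost $\mu_n$
of the simplest such algorithm. Their result implies
\begin{equation}\label{mun}
    \mu_n=n^{\frac12\log_\kappa n+O(\log\log n)}.
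\end{equation}
No algorithm with a constant smaller than $\frac12$ is known; see
\citet{le26} for a recent account. The same constant appears in the lower
bounds of order $n^{k/4}$ that \citet{rossman08,rossman14} proved for
constant-depth and monotone circuits detecting cliques of fixed size $k$
at the threshold density, if one formally puts $k=2\log_\kappa n$.

The second question, due to \citet{karp76}, is whether an independent set
of size $(1+\eta)\log_\kappa n$ can be found in polynomial time for some
$\eta>0$. Running the greedy algorithm first and searching the remaining
vertices exhaustively takes time
\begin{equation}\label{hybrid}
    n^{(\eta^2/2+o(1))\log_\kappa n}\qquad(0<\eta<1);
\end{equation}
this combination was used by \citet{ks98}. The factor of two between the
greedy size and the maximum persists in sparse random graphs. The
evidence that it cannot be reduced concerns particular classes of
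algorithms: Metropolis processes \citep{jerrum92,ce15}, local algorithms
\citep{gs17,rv17}, and low-degree polynomials and shallow circuits
\citep{wein22,gjw24}.

We connect the two questions by a reduction that applies to all
algorithms. \emph{The constant $\frac12$ in \eqref{mun} is optimal if and
only if the constant $\eta^2/2$ in \eqref{hybrid} is optimal.} In
particular, a polynomial-time solution of Karp's problem for a single
$\eta$ would solve the MIS problem in time
\[
    n^{(\frac12-\frac{\eta^2}2+o(1))\log_\kappa n}.
\]

The constants can be read from the expected number of independent sets
of size $x\log_\kappa n$, which is $n^{(x-x^2/2+o(1))\log_\kappa n}$.
Exhaustive search pays for the top of this parabola, at $x=1$. An
algorithm for Karp's problem lands beyond the top, at $x=1+\eta$. If its
output were uniformly distributed, we could collect all independent sets
of that size by repetition and extend them to a maximum one, without ever
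visiting the top. But an algorithm may always return the same set, or may
avoid exactly those sets that extend to a larger one. Our main step is to
show that a suitable random modification of the input forces \emph{every}
algorithm to return \emph{every} independent set with nearly its fair
share of probability.

Two earlier lines of work are close to this argument.
\citet{dkk21} proved tight conditional lower bounds for $k$-SUM with many
solutions by a reduction from instances with few solutions. They add
noise to stop the solver from repeating useless answers, and our strategy
is the analogue of theirs. \citet{hs23,hs24} amplify algorithms for the
planted clique problem by embedding a small instance into a larger random
one and by passing to random induced subgraphs; we use both operations.
Here the algorithm is assumed to work only on graphs with nothing
planted, and the event to be controlled has quasi-polynomially or
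exponentially small probability, whose exponent must be preserved. In the
opposite direction to our reduction, \citet{jp00} showed that hardness of
Karp's problem implies hardness of finding large cliques after a clique
of size below $2\log_2n$ has been planted.

The reduction has three kinds of consequences.
\begin{description}
\item[\qquad Exponents:] One hypothesis, the optimality of exhaustive
search, determines the cost of every approximation ratio between
$\frac12$ and $1$, and is also implied by the optimality of
\eqref{hybrid} for any one ratio.

\item[\qquad Densities:] The proof is uniform in $p$. It covers random
graphs of large constant average degree, where the lower bounds are
exponential in $n$.

\item[\qquad Assumptions:] Near the maximum, hardness follows from the
usual planted clique conjectures. To our knowledge, no hardness of
approximation in $\Gnp$ had been derived from them.
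\end{description}
The reductions and equivalences are unconditional. The lower bounds
deduced from them are conditional, and we state the hypothesis in each
case. Section~\ref{sec:cost} proves the equivalence, and
Section~\ref{sec:planted} treats planted sets.

\medskip
\noindent\textbf{Notations}. We assume $0<p\le p_0$ for a fixed $p_0<1$,
and write
\[
    q:=1-p,\qquad \kappa:=1/q,\qquad d:=np,\qquad
    L:=\log_\kappa d,\qquad \Lambda:=L\log d,
\]
where $\log$ is the natural logarithm. The parameter $d$ is always
larger than a suitable constant. Implied constants may depend on $p_0$
and on other parameters declared fixed. ``Whp'' means with probability
tending to $1$ as $n\to\infty$. Algorithms are randomized and may toss
coins of prescribed bias. Their time bounds hold on every input, and
their success probabilities refer to both the graph and the coins.

\section{Cost of finding large independent sets}\label{sec:cost}

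\subsection{Preliminaries and main result}

\paragraph{First moments.}
Since $p\le\log\kappa\le p/(1-p_0)$, we have $L\asymp n(\log d)/d$. In
particular $\log n=O(L)$, so polynomial factors in $n$ are $e^{O(L)}$.
The expected number of independent $k$-sets is
\[
    E_k=E_{n,k}:=\binom nk q^{\binom k2}.
\]
From $(n/k)^k\le\binom nk\le(en/k)^k$ and $n/L\asymp d/\log d$, we get
\begin{equation}\label{Ek}
    \log E_k=\Bigl(x-\frac{x^2}2\Bigr)\Lambda+O(L\log\log d)
    \qquad(k=xL),
\end{equation}
uniformly for $x$ in a compact subset of $(0,\infty)$. Also,
\begin{equation}\label{ratio}
    \frac{E_{j+1}}{E_j}=\frac{(n-j)q^j}{j+1}\le\frac1{pL}\le1
    \qquad(j\ge L).
\end{equation}
For $1\le j=xL\le L+1$ we have $en/j\le d/x$, and hence
$\log E_j\le(x-x^2/2)\Lambda+O(L)$. Together with \eqref{ratio}, this
gives
\begin{equation}\label{total}
    \sum_jE_j\le e^{\Lambda/2+O(L)}\le e^\Lambda.
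\end{equation}

\paragraph{Two regimes.}
In the \emph{dense regime}, $p$ is fixed and $n\to\infty$; then
$e^{\Lambda}=n^{(1+o(1))\log_\kappa n}$. In the \emph{sparse regime},
$p=d/n$, and we let first $n\to\infty$ and then $d\to\infty$; then
$\Lambda\sim n(\log d)^2/d$. The symbol $o(1)$ refers to the limit of the
regime under consideration. In both regimes $L\log\log d=o(\Lambda)$, and
\begin{equation}\label{alpha}
    \alpha(G)=(2+o(1))L\qquad\text{whp};
\end{equation}
see \citet{be76} and \citet{frieze90}.

\paragraph{Exponents.}
The \emph{exponent} of a task is the infimum of those $c\ge0$ for which
some algorithm performs the task whp in time $O(e^{c\Lambda})$. In the
sparse regime we take this infimum for each fixed $d$, and then its lower
limit as $d\to\infty$. Let $c_*$ be the exponent of finding a maximum
independent set of $\Gnp$. For $0<\eta<1$, let $c(\eta)$ be the exponent
of finding an independent set with at least $(1+\eta)L$ vertices. By
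\eqref{total} and Markov's inequality, exhaustive search gives
$c_*\le\frac12$.

\begin{thm}\label{thm:main}
In the dense regime (for each fixed $p$), and also in the sparse regime,
\begin{equation}\label{main}
    c_*-\frac{1-\eta^2}2\;\le\;c(\eta)\;\le\;\eta^2c_*
    \qquad(0<\eta<1).
\end{equation}
Consequently, in each regime the following statements are equivalent:
\begin{itemize}
\item[\rm(i)] $c_*=\frac12$;
\item[\rm(ii)] $c(\eta)=\eta^2/2$ for some $\eta\in(0,1)$;
\item[\rm(iii)] $c(\eta)=\eta^2/2$ for every $\eta\in(0,1)$.
\end{itemize}
\end{thm}

The upper bound in \eqref{main} is the argument behind \eqref{hybrid}.
The lower bound comes from the next theorem, which holds for all $n$ and
all $p\le p_0$ with $d$ large enough.

\begin{thm}\label{thm:list}
Let $L\le k\le3L$. Suppose that an algorithm $\A$ runs in time $T\ge1$
and returns an independent $k$-set of $\Gnp$ with probability at least
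$\delta\ge e^{-\Lambda}$. Then there is an algorithm that runs in time
\[
    \frac{T}{\delta}\,E_k\,(\log d)^{O(L)}
\]
and, with probability $1-O(1/n)$, lists all independent sets of $\Gnp$
with at least $k$ vertices.
\end{thm}

We first prove an inequality for product measures, then apply it to a
single call of $\A$, and finally repeat the call.

\subsection{A correlation inequality}

Consider independent Bernoulli$(p)$ variables $x=(x_e)$ indexed by a
finite set. A \emph{density} is a function $f\ge0$ with $\EE f=1$. Its
relative entropy is $D(f):=\EE(f\log f)$.

\begin{lem}\label{lem:corr}
Let $0<\ve,\rho<1$. Let $F$ be a random set of coordinates, independent
of $x$, with $\PP(e\in F)\le\rho$ for every $e$. Form $y$ from $x$ by
resampling every coordinate outside $F$, and by resampling each
coordinate in $F$ independently with probability $\ve$. Then, for any two
densities $f$ and $g$,
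\[
    \EE\bigl(f(x)g(y)\bigr)\ge
    \exp\Bigl(-\frac{2\rho}{\ve}\bigl(D(f)+D(g)\bigr)\Bigr).
\]
\end{lem}

The proof combines Shearer's entropy inequality \citep{cgfs86} with
reverse hypercontractivity. The use of the latter to enlarge rare events
follows \citet{lhv20}. Let $R_\ve$ be the Markov operator that resamples
each coordinate independently with probability $\ve$, and put
$\|g\|_u:=(\EE g^u)^{1/u}$. \citet{mos13} proved that, on every finite
product probability space and for every positive function $g$,
\begin{equation}\label{mos}
    \|R_\ve g\|_v\ge\|g\|_u
    \qquad\text{if } v<u<1\text{ and }1-\ve\le\frac{1-u}{1-v}.
\end{equation}
The condition does not involve $p$, which is why the argument also works
for sparse graphs.

\begin{proof}
Take $u=\ve/2$ and $v=u/(u-1)$. Then $(1-u)/(1-v)=(1-u)^2\ge1-\ve$. The
reverse H\"older inequality and \eqref{mos} give
\[
    \EE(f\,R_\ve g)\ge\|f\|_u\|R_\ve g\|_v\ge\|f\|_u\|g\|_u
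\]
for positive $f,g$. The outer inequality extends to nonnegative $f,g$ by
continuity. For a density $f$, Jensen's inequality under the law with
density $f$ gives $\EE f^u\ge e^{(u-1)D(f)}$, so that
$\|f\|_u\ge e^{-2D(f)/\ve}$. Thus
\begin{equation}\label{two}
    \EE(f\,R_\ve g)\ge
    \exp\Bigl(-\frac2\ve\bigl(D(f)+D(g)\bigr)\Bigr).
\end{equation}

For a fixed set $F$, let $f_F$ be the conditional expectation of $f$
given $(x_e)_{e\in F}$. Order the coordinates. Under the law with density
$f$, let $D_e\ge0$ be the expected relative entropy, with respect to
Bernoulli$(p)$, of the conditional law of $x_e$ given all earlier
coordinates. The chain rule gives $D(f)=\sum_eD_e$. It gives the same
formula for $D(f_F)$, with $e$ restricted to $F$ and the conditioning
restricted to the earlier coordinates in $F$. By convexity, conditioning
on fewer coordinates does not increase a term. Hence
$D(f_F)\le\sum_{e\in F}D_e$, and averaging over $F$ yields
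\begin{equation}\label{shearer}
    \EE_F\,D(f_F)\le\rho D(f).
\end{equation}
The same holds for $g$.

Given $F$, the expectation of $f(x)g(y)$ equals $\EE(f_F\,R_\ve g_F)$.
Apply \eqref{two} to the densities $f_F$ and $g_F$, average over $F$
by Jensen's inequality, and use \eqref{shearer}.
\end{proof}

\subsection{Analysis of one trial}

Let $\A$, $k$, $T$ and $\delta$ be as in Theorem~\ref{thm:list}. For a
vertex set $Q$, let $\PP_Q$ denote the law of $\Gnp$ conditioned on $Q$
being independent. Under $\PP_Q$, the pairs not contained in $Q$ are still
independent Bernoulli$(p)$ variables.

\paragraph{Symmetrization.}
We let $\A$ relabel its input by a uniformly random permutation and undo
the relabelling on its output. This preserves its success probability.
For a $k$-set $S$, let $\varphi_S(G)$ be the probability that $\A$ returns
$S$ on input $G$. By symmetry, the mean $w$ of $\varphi_S$ under $\PP_S$
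does not depend on $S$. The success probability of $\A$ is therefore
$\binom nkq^{\binom k2}w=E_kw$, and \eqref{total} gives
\begin{equation}\label{w}
    1\ge w\ge\frac{\delta}{E_k}\ge e^{-2\Lambda}.
\end{equation}

\paragraph{The procedure.}
Put $\ve:=1/\log d$ and let $0<\rho\le\ve^2$. A \emph{trial} on a graph
$G$ consists of three steps.
\begin{enumerate}
\item Choose a vertex set $W$, including each vertex independently with
probability $\rho$.
\item Build a graph $G'$ on all $n$ vertices, treating the pairs
independently. A pair inside $W$ is copied from $G$ with probability
$1-\ve$. Every pair that is not copied becomes an edge with probability
$p$.
\item Run $\A$ on $G'$. Return its output if this is an independent
$k$-set of $G$.
\end{enumerate}
A trial takes time $T+n^{O(1)}$.

\begin{prop}\label{prop:trial}
Let $S\subseteq Q$ be fixed vertex sets with $|S|=k$ and $|Q|=h$. With
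$\PP_Q$-probability at least $1-e^{-2\Lambda}$, the graph $G$ is such that
a trial on $G$ returns $S$ with probability at least
\begin{equation}\label{pi}
    \pi:=\rho^k(1-\rho)^{h-k}\,\frac{\delta}{E_k}\,e^{-17L}.
\end{equation}
\end{prop}

\begin{proof}
Fix a graph $G$ in which $Q$ is independent. Consider the event that
$W\cap Q=S$ and that $S$ is independent in $G'$. Its probability is
\begin{equation}\label{event}
    \rho^k(1-\rho)^{h-k}(1-\ve p)^{\binom k2}
    \ge\rho^k(1-\rho)^{h-k}e^{-9L},
\end{equation}
because $\ve pk^2\le9\ve pL^2\le9\ve\Lambda=9L$. Let $\psi(G)$ be the
conditional expectation of $\varphi_S(G')$ given this event. It is enough
to prove that the set
\[
    B:=\{G:\psi(G)<we^{-8L}\}
\]
has $\PP_Q$-probability at most $e^{-2\Lambda}$.

Given the event, $W$ consists of $S$ and a $\rho$-random subset of the
vertices outside $Q$. Take as coordinates all pairs not contained in $S$,
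and let $F$ be the set of coordinates lying inside $W$. Every coordinate
has an endpoint outside $S$, so it belongs to $F$ with probability at
most $\rho$. On these coordinates, $G'$ is obtained from $G$ exactly as
$y$ is obtained from $x$ in Lemma~\ref{lem:corr}. Moreover, $F$ never
contains a pair inside $Q$. Thus $\psi$ depends only on the pairs not
contained in $Q$. We may therefore regard it as a function on the product
space of $\PP_S$, and $\PP_Q(B)=\PP_S(B)=:\beta$.

Suppose that $\beta>e^{-2\Lambda}$. With respect to $\PP_S$, consider the
densities
\[
    f:=\mathbf 1_B/\beta,\qquad g:=\varphi_S/w.
\]
We have $D(f)=\log(1/\beta)\le2\Lambda$. Since $g\le1/w$, we also have
$D(g)\le\log(1/w)\le2\Lambda$ by \eqref{w}. Lemma~\ref{lem:corr} and
$\rho\le\ve^2$ now give
\[
    \EE(f\psi)=w\,\EE\bigl(f(x)g(y)\bigr)\ge we^{-8\ve\Lambda}=we^{-8L}.
\]
But $\EE(f\psi)$ is the average of $\psi$ over $B$, which is strictly less
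than $we^{-8L}$. This contradiction proves the proposition.
\end{proof}

\subsection{From finding to listing}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Take $\rho=\ve^2$ and apply Proposition~\ref{prop:trial} with $Q=S$, so
that
\[
    \pi=\frac{\delta}{E_k}(\log d)^{-2k}e^{-17L}.
\]
Perform $\lceil2\Lambda/\pi\rceil$ independent trials and record all sets
returned. Conditionally on a given $k$-set being independent, it is
missed with probability at most
\[
    e^{-2\Lambda}+(1-\pi)^{2\Lambda/\pi}\le2e^{-2\Lambda}.
\]
The expected number of independent $k$-sets that are missed is thus at
most $2E_ke^{-2\Lambda}\le2e^{-\Lambda}=O(1/n)$.

Remove duplicates from the list. Then extend each listed set by
backtracking, adding only vertices whose labels exceed all those already
present. If no $k$-set was missed, this produces every independent set of
size at least $k$ exactly once, in polynomial time per set. By
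\eqref{ratio}, the expected number of these sets is at most $nE_k$. We
stop after $n^2E_k$ sets, which by Markov's inequality causes a failure
with probability at most $1/n$. Since $E_k/\delta\ge1$ by \eqref{w}, the
total time is $(TE_k/\delta)(\log d)^{O(L)}$.
\end{proof}

The algorithm needs only an upper bound on $T/\delta$, since it can repeat
trials until the corresponding time has elapsed. Whenever
$\alpha(G)\ge k$, the largest set in the complete list is a maximum
independent set. By \eqref{Ek} and \eqref{alpha}, we obtain the following
form of the reduction.

\begin{cor}\label{cor:mis}
In either regime, fix $0<\eta<1$ and $0\le c\le1$. Suppose that an
algorithm runs in time $T$ and finds an independent set of size
$(1+\eta+o(1))L$ with probability at least $\delta$, where
$T/\delta\le e^{c\Lambda}$ for all large $n$. (In the sparse regime,
suppose this for an unbounded set of values of $d$.) Then
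\[
    c_*\le c+\frac{1-\eta^2}2.
\]
\end{cor}

Thus, if $c_*=\frac12$, no polynomial-time algorithm reaches size
$(1+\eta)L$ even with probability $e^{-c\Lambda}$, for any $c<\eta^2/2$.

Theorem~\ref{thm:list} also detects improvements of lower order. For fixed
$p$ and $k=L+z$ with $0\le z\le L/2$, the estimates \eqref{mun} and
\eqref{Ek} give $E_k=\mu_n\,\kappa^{-z^2/2}\,n^{O(\log\log n)}$. A
polynomial-time algorithm that reaches size $L+z$ whp, with
$z/\sqrt{\log n\log\log n}\to\infty$, would therefore beat exhaustive
search by the superpolynomial factor $\kappa^{(1/2-o(1))z^2}$. For
comparison, the method of \citet{ks98} reaches any constant multiple of
$\sqrt{\log n}$ for $z$ in polynomial time.

\subsection{Comparison of the exponents}

For the upper bound in \eqref{main}, we use the following standard
property of the greedy algorithm.

\begin{lem}\label{lem:greedy}
Fix $0<t<1$ and put $s:=\lfloor(1-t)L\rfloor$ and
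$m:=\lfloor d^t/(4p)\rfloor$. In either regime, a polynomial-time
algorithm finds whp an independent $s$-set $I$ and a disjoint $m$-set $U$
with no edges between $I$ and $U$. Conditionally on its success, $G[U]$
has law $\mathscr G_{m,p}$.
\end{lem}

\begin{proof}
Split the vertices into two halves. Scan the first half, adding to $I$
each vertex with no neighbor in $I$, until $|I|=s$. Then let $U$ consist of
the first $m$ vertices of the second half with no neighbor in $I$. In both
stages, each vertex scanned is accepted with conditional probability at
least $q^s\ge d^{t-1}$. A binomial variable with parameters
$\lfloor n/2\rfloor$ and $d^{t-1}$ has mean asymptotic to $d^t/(2p)$, which
tends to infinity with $n$. It therefore exceeds $m$ whp, and $m\ge s$ for
large $d$. No pair inside $U$ has been examined.
\end{proof}

The parameters $L$ and $\Lambda$ of $\mathscr G_{m,p}$ are
\begin{equation}\label{scale}
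    L'=(t+o(1))L,\qquad \Lambda'=(t^2+o(1))\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $c(\eta)\le c_*\le\frac12$, we can apply Corollary~\ref{cor:mis} with
$\delta=\frac12$ and any $c\in(c(\eta),1]$. This gives the lower bound in
\eqref{main}.

For the upper bound, fix $t\in(\eta,1)$ and apply Lemma~\ref{lem:greedy}.
Find a maximum independent set of $G[U]$ and add it to $I$. By
\eqref{alpha} and \eqref{scale}, the resulting independent set has whp
\[
    (1-t)L+(2t+o(1))L\ge(1+\eta)L
\]
vertices. In the dense regime, \eqref{scale} shows that
$c(\eta)\le t^2c_*$.

In the sparse regime, put $d':=d^t/4$. Since $p\le d'/m$, we can first add
random edges to $G[U]$ to give it the law $\mathscr G_{m,d'/m}$, and then
use an MIS algorithm for average degree $d'$. Its output is also
independent in $G$, and \eqref{scale} still holds. Letting $d'$ run
through a sequence that attains the lower limit $c_*$, we again obtain
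$c(\eta)\le t^2c_*$. In both regimes, letting $t$ decrease to $\eta$
proves \eqref{main}.

If $c_*=\frac12$, both bounds in \eqref{main} equal $\eta^2/2$, so (i)
implies (iii). Clearly (iii) implies (ii). Finally, (ii) and the upper
bound give $c_*\ge\frac12$, which is (i).
\end{proof}

\section{Planted independent sets}\label{sec:planted}

In this section $p$ is fixed, so that $L=\log_\kappa n+O(1)$. In the
\emph{planted model} of size $h$, we choose a uniformly random $h$-set $Q$
and draw $G$ from $\PP_Q$. The task is to recover $Q$ from $G$. For
$p=\frac12$, taking complements gives the planted clique problem of
\citet{jerrum92} and \citet{kucera95}, which is solvable in polynomial
time when $h$ is at least a constant multiple of $\sqrt n$
\citep{aks98}.

The \emph{planted clique conjecture} asserts that for $h=\lceil n^b\rceil$,
with $0<b<\frac12$ fixed, no polynomial-time algorithm distinguishes the
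planted model from $\mathscr G_{n,1/2}$ with error probability at most
$\frac13$. The \emph{strongish planted clique hypothesis} of \citet{mrs21}
asserts that, for some such $b$, time $n^{\Omega(\log n)}$ is necessary. We
use it in the form that excludes time $n^{c_0\log n}$ for some constant
$c_0>0$. By \eqref{alpha}, recovering $Q$ whp suffices to distinguish the
two models.

\subsection{Recovery from independent trials}

\begin{prop}\label{prop:planted}
Fix $\gamma>0$. Let $\A$, $k$, $T$ and $\delta$ be as in
Theorem~\ref{thm:list}, and suppose that $k\ge(1+\gamma)L$ and
$h\ge\max\{k,(2+\gamma)L\}$. Then the planted $h$-set can be recovered whp
in time
\[
    \frac T\delta\,E_k\,n^{O(1)}
    \max\Bigl\{1,\frac{k(\log d)^2}{h}\Bigr\}^k.
\]
The last factor equals $1$ when $h\ge(\log n)^4$ and $n$ is large, and it
is always $n^{O(\log\log n)}$.
\end{prop}

\begin{proof}
Take $\rho:=\min\{\ve^2,k/h\}$, and let $\pi$ be given by \eqref{pi}. Call
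a $k$-subset $S$ of $Q$ \emph{good} for $G$ if a trial returns $S$ with
probability at least $\pi$ and every vertex outside $Q$ has a neighbor in
$S$. By Proposition~\ref{prop:trial}, a given $S$ fails to be good with
probability at most $e^{-2\Lambda}+nq^k=o(1)$. By Markov's inequality, whp
at least half of the $k$-subsets of $Q$ are good. When this happens, a
trial returns a good set with probability at least
\[
    \frac12\binom hk\pi
    \ge\frac12\Bigl(\frac{\rho h}{k}\Bigr)^k e^{-2k-17L}\,
    \frac{\delta}{E_k}=:\pi',
\]
where we used $\binom hk\ge(h/k)^k$ and
$(1-\rho)^h\ge e^{-2\rho h}\ge e^{-2k}$.

Perform $\lceil n/\pi'\rceil$ trials. For each set $S$ returned, compute
the set of all vertices with no neighbor in $S$, and output it if it is an
independent $h$-set. Whp some trial returns a good $S$, and for a good $S$
the computed set is exactly $Q$. The running time is as stated.

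It remains to exclude other outputs. An $h$-set with $i\ge1$ vertices
outside $Q$ contains at least $i(h-1)/2$ pairs not contained in $Q$. The
expected number of independent $h$-sets other than $Q$ is therefore at
most
\[
    \sum_{i\ge1}\bigl(hn\,q^{(h-1)/2}\bigr)^i=o(1),
\]
since $h\ge(2+\gamma)L$.
\end{proof}

\subsection{Hardness near the maximum}

\begin{thm}\label{thm:near}
Let $a=a(n)$ be an integer with $0\le a\le L/2$. Suppose that an algorithm
runs in time $T\ge1$ and, with probability at least $\frac12$, finds an
independent set of size at least $\alpha(G)-a$ in $\Gnp$. Then, for every
$h\ge(\log n)^4$, the planted $h$-set can be recovered whp in time
$T\,n^{O(a+1)}$.
\end{thm}

\begin{proof}
Let $k_1$ be the largest integer with $E_{k_1}\ge n$. By \eqref{Ek} and
\eqref{ratio}, $k_1=(2+o(1))L$. The classical second moment estimate shows
that $\alpha(G)\ge k_1$ whp, because $E_{k_1}\to\infty$; see
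\citet[Chapter~11]{bollobas01}. Discarding vertices from its output if
necessary, the algorithm thus finds an independent set of size
$k:=k_1-a$ with probability at least $\frac13$. For $1\le j\le k_1+1$,
\[
    \frac{E_{j-1}}{E_j}=\frac{j\kappa^{j-1}}{n-j+1}\le n^{1+o(1)}.
\]
Since $E_{k_1+1}<n$, it follows that $E_k\le n^{2a+3}$. Also
$k\ge(\frac32-o(1))L$, so Proposition~\ref{prop:planted} applies.
\end{proof}

\begin{cor}\label{cor:pc}
Let $p=\frac12$.
\begin{itemize}
\item[\rm(i)] Under the planted clique conjecture, there is no constant
$a$ for which a polynomial-time algorithm finds an independent set of
size at least $\alpha(G)-a$ with probability at least $\frac12$.
\item[\rm(ii)] Under the strongish planted clique hypothesis, there are
constants $\gamma,c>0$ such that no algorithm of time $n^{c\log n}$ finds
whp an independent set of size $(2-\gamma)\log_2n$.
\end{itemize}
\end{cor}

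\begin{proof}
Part (i) is Theorem~\ref{thm:near} with $a$ constant. For (ii), let
$\gamma<\frac14$ and $a=\lceil2\gamma L\rceil$. By \eqref{alpha}, such an
algorithm comes within $a$ of the maximum whp. The planted set can then be
recovered in time $n^{(c+O(\gamma))\log n}$, which contradicts the
hypothesis when $c$ and $\gamma$ are small enough.
\end{proof}

\subsection{The exponent of the planted problem}

The hypothesis $c_*=\frac12$ can itself be stated in terms of planted
sets. For a fixed $C>2$, let $c_{\rm pl}(C)$ be the exponent of recovering
a planted set of size $\lceil CL\rceil$.

\begin{thm}\label{thm:pl}
For every fixed $p$ and $C>2$,
\[
    \frac12-c_*\;\le\;\frac12-c_{\rm pl}(C)\;\le\;
    (C-1)^2\Bigl(\frac12-c_*\Bigr).
\]
In particular, the statements of Theorem~\ref{thm:main} in the dense
regime are equivalent to $c_{\rm pl}(C)=\frac12$, for one or for every
$C>2$.
\end{thm}

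\begin{proof}
Proposition~\ref{prop:planted} with $k=\lceil(1+\eta)L\rceil$, together
with \eqref{Ek} and \eqref{main}, gives
\[
    c_{\rm pl}(C)\le c(\eta)+\frac{1-\eta^2}2
    \le\eta^2c_*+\frac{1-\eta^2}2.
\]
Letting $\eta\to1$ proves the first inequality.

For the second, we may assume $c_{\rm pl}(C)<\frac12$. Fix
$c\in(c_{\rm pl}(C),\frac12)$ and a recovery algorithm $\mathscr B$ of time
$O(e^{c\Lambda})$. Fix $0<t<1/(C-1)$, apply Lemma~\ref{lem:greedy}, and run
$\mathscr B$ on $G[U]$ with $h=\lceil CL'\rceil$. Nothing is planted in
$G[U]$. Nevertheless, the probability that $\mathscr B$ returns an
independent $h$-set is
\[
    \sum_{Q\subseteq U,\ |Q|=h}q^{\binom h2}\,
    \PP_Q(\mathscr B\text{ returns }Q)=(1-o(1))E_{m,h},
\]
since the average over $Q$ of the last probability is the success
probability of $\mathscr B$ in the planted model.

Adding this set to $I$ gives an independent set of size $(1+\eta+o(1))L$,
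where $\eta:=(C-1)t<1$. By \eqref{Ek} and \eqref{scale}, the time $T$ and
success probability $\delta$ of this procedure satisfy
\[
    \frac T\delta\le
    \exp\Bigl(\Bigl(c+\frac{C^2}2-C+o(1)\Bigr)t^2\Lambda\Bigr).
\]
The coefficient $(c+C^2/2-C)t^2$ equals $\eta^2/2-(\frac12-c)t^2$, which is
less than $1$. Corollary~\ref{cor:mis} therefore yields
$c_*\le\frac12-(\frac12-c)t^2$. Let $c$ decrease to $c_{\rm pl}(C)$ and $t$
increase to $1/(C-1)$.
\end{proof}

\section*{Concluding remarks}

Unless exhaustive search can be beaten in the exponent, Karp's question
has a negative answer in both dense and sparse random graphs, and the
greedy algorithm followed by exhaustive search has the optimal exponent
for every approximation ratio between $\frac12$ and $1$. We have not
determined $c_*$. By Corollary~\ref{cor:mis}, to prove $c_*<\frac12$ it
would be enough to reach size $(1+\eta)L$, for a single $\eta$, with a
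ratio of time to success probability at most $e^{c\Lambda}$ for some
$c<\eta^2/2$. Three further questions remain.
\begin{itemize}
\item[--] Does the strongish planted clique hypothesis alone imply
$c(\eta)>0$ for every $\eta>0$? Our reduction pays the factor $E_k$, and
gives this conclusion only for $\eta$ close to $1$.

\item[--] The MIS algorithm obtained from Theorem~\ref{thm:list} is
correct whp, as the definition of $c_*$ requires, whereas exhaustive
search is correct on every graph. Can the reduction be made to certify
optimality?

\item[--] Is the value of $c_*$ the same for all fixed $p$ and in the
sparse regime?
\end{itemize}

\end{document}
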